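\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\A{{\cal A}}
\def\H{{\cal H}}
\def\PI{{\cal PI}}
\def\Ad{{\mathrm{Ad}}\,}
\def\Tr{{\mathrm{Tr}}}
\def\Sch{{\mathrm{Sch}}\,}
\def\e{\epsilon}

\title{\huge Relative Entropy and the\\ Ryu--Takayanagi Formula in CFT}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Combining half-sided modular inclusions, a duality for Araki's relative entropy and Kosaki's formula, we compare the vacuum entropy of any finite union of intervals with the Ryu--Takayanagi formula, in an arbitrary complete two-dimensional conformal net. The difference is bounded in terms of the spectral gap and the logarithm of the number of states with energy below $c/12$. Hence the formula, with all its phase transitions, holds at large central charge $c$ if this number is subexponential in $c$ and the gap is much larger than $1/c$. Nothing is assumed about operator product coefficients, and the replica trick is not used. For two intervals the threshold can be lowered to any value above $c/16$, and our remaining error, of order $\sqrt c$, is optimal.
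\end{abstract}

\newpage

\section{Introduction}

According to Ryu and Takayanagi \cite{RT}, the entropy of a region in a CFT with a gravitational dual is the area of a minimal surface. In two dimensions this can be stated without mentioning gravity. Let $E$ be a union of $n$ intervals of the circle, with set of endpoints $X$. If the central charge $c$ is large and there are few operators of low dimension, the regularized vacuum entropy of $E$ is expected to be, to leading order in $c$,
\begin{equation}\label{R}
R(X)=\frac c3\,\min_{\Pi}\sum_{\{x,y\}\in\Pi}\ln d(x,y)\ .
\end{equation}
Here $d$ is the chordal distance and $\Pi$ runs over the non-crossing pairings of $X$.

Headrick \cite{Hea} studied the resulting phase transition in the mutual information of two intervals. Hartman \cite{Har} and Faulkner \cite{Fau} obtained \eqref{R} by the replica trick, provided that a vacuum conformal block, or a handlebody, dominates the replica partition functions. Away from degenerate configurations this dominance is an assumption, and for R\'enyi entropies it can fail in the presence of a light scalar \cite{BKZ}. For the thermal free energy, and so for the second R\'enyi entropy of two intervals, Hartman, Keller and Stoica \cite{HKS} showed that a sparse spectrum suffices. To our knowledge it has remained open, even at a physical level of rigour, whether a condition on the spectrum alone gives \eqref{R} for the von Neumann entropy.

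Longo and Xu \cite{LX} gave the question a precise meaning, by defining a regularized entropy $G(E)$ through Araki's relative entropy. They computed it for free fermions, found that $G(E)$ and $G(E')$ can differ when the global index exceeds one, and asked what happens in full CFT, where the index is one. For chiral nets, Xu has since proved finiteness in general and a two-interval duality relation in the completely rational case \cite{X18,X26}. He also bounds the mutual information by $\ln\Tr\,e^{-\beta L_0}$. At the transition point this bound has $\beta\approx3.53<2\pi$, so modular invariance makes it of order $c$, however sparse the spectrum is.

In this paper we treat complete nets, that is, nets with discrete spectrum, the split property and Haag duality for unions of intervals. Rationality is not required. Let $N(\Delta)$ be the number of states of energy at most $\Delta$, and let $g$ be the spectral gap (or $1$, if the gap is larger). We obtain the following results.

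1) Theorem \ref{main}: for each $X$ there are constants $\kappa<1/12$ and $C$ such that every complete net satisfies
$$
0\le R(X)-G(E)\le 2(n-1)\ln N(\kappa c)+C\Big(\sqrt{c/g}+1/g\Big)\ .
$$
So the Ryu--Takayanagi formula holds, for any number and position of the intervals, along every sequence of complete nets with $cg\to\infty$ and $\ln N(\kappa c)=o(c)$ for all $\kappa<1/12$ (Corollary \ref{largec}).

2) Corollary \ref{two} and Proposition \ref{lower}: for two intervals with cross ratio $z$, sparseness up to $\kappa c$ for a single $\kappa>1/16$ is enough, and the mutual information is then
$$
F(z)=\frac c3\max\Big(0,\ln\frac z{1-z}\Big)+o(c)\ ,
$$
uniformly in $z$. Moreover $F(1/2)$ is at least of order $\sqrt c$ in every complete net. Thus the term $\sqrt c$ in 1) cannot be removed. A correction of this size at the transition was predicted in \cite{DW,MWW}.

The main new step is that, in \emph{every} complete net, one of the $2n$ intervals determined by $X$ has a canonical purification whose mean energy lies below the black hole threshold $c/12$, in a suitable conformal frame. It rests on a theorem of Ceyhan and Faulkner \cite{CF}, from their proof of the quantum null energy condition, and on the duality $G(E)=G(E')$. Our proof of the latter adapts Xu's use of spatial derivatives \cite{X26}. The conformal frame is chosen as in the energy inequalities of Fewster and Hollands \cite{FH}. To finish we use an idea from the proofs of the area law for gapped spin chains \cite{Has,AKLV}.

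The scope of the result should be kept in mind. The inequality in 1) is unconditional, but it is informative only when $\ln N(\kappa c)$ is small compared with $c$. This is the kind of sparseness assumed in \cite{Har}, and it is stronger than that of \cite{HKS}. We know of no rigorous construction of a sequence of theories with this property; see Section \ref{examples}.

Section \ref{prelim} collects the facts on relative entropy and conformal nets that we need. Finiteness and duality are established in Section \ref{complete}. Section \ref{light} contains the proof of the main theorem, and Section \ref{cons} its consequences.

\section{Preliminaries}\label{prelim}

\subsection{Relative entropy and half-sided modular inclusions}

Let $M$ be a von Neumann algebra with a cyclic and separating unit vector and modular conjugation $J$. A normal state $\phi$ has a unique representative $\xi_\phi$ in the natural cone, its \emph{canonical purification} in the terminology of \cite{DF}. The map $\phi\mapsto\xi_\phi$ is norm continuous, $J\xi_\phi=\xi_\phi$, and $\xi_\phi$ is cyclic if $\phi$ is faithful.

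If a vector $\psi$ induces $\phi$ on $M$ and $\phi'$ on $M'$, Araki's relative entropy is
$$
S(\phi,\sigma)=-\langle\psi,\ln(d\sigma/d\phi')\,\psi\rangle\ ,
$$
where $d\sigma/d\phi'$ is Connes' spatial derivative. For the next theorem see \cite[Ch. 5]{OP} and \cite{Kos}. All states are normal.

\begin{theorem}\label{props}
(1) $S$ is non-negative and lower semicontinuous, and it does not increase under normal unital completely positive maps.

(2) If $\phi$ is a state on a tensor product, with marginals $\phi_k$, then
$$S(\phi,\otimes_k\sigma_k)=S(\phi,\otimes_k\phi_k)+\sum_kS(\phi_k,\sigma_k)\ .$$

(3) If $\phi=\lambda\phi_1+(1-\lambda)\phi_2$ is a convex combination of states, then
$$\lambda S(\phi_1,\sigma)\le S(\phi,\sigma)-\lambda\ln\lambda-(1-\lambda)\ln(1-\lambda)\ .$$

(4) (Kosaki's formula) With $x_t,y_t$ ranging over $M$-valued step functions,
$$
S(\phi,\sigma)=\sup_{k\in\mathbb N}\ \sup_{x_t+y_t=1}\Big(\ln k-\int_{1/k}^\infty\big(\phi(x_t^*x_t)+t^{-1}\sigma(y_ty_t^*)\big)\frac{dt}t\Big)\ .
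$$
\end{theorem}

Part (2) of the following lemma is \cite[Lemma 3.1]{X26}. We repeat its proof, since it also gives (1).

\begin{lemma}\label{balance}
Let $\psi$ be a cyclic and separating unit vector, with states $\phi,\phi'$ on $M,M'$. Let $\sigma,\sigma'$ be faithful states on $M,M'$ such that $S=S(\phi,\sigma)$ and $S'=S(\phi',\sigma')$ are finite. Put $D=d\sigma/d\sigma'$.

(1) $\|(D^{it}-1)\psi\|\le\sqrt{2|t|(S+2)}+\sqrt{2|t|(S'+2)}$.

(2) If $\psi$ is in the domain of $\ln D$, then $S-S'=-\langle\psi,\ln D\,\psi\rangle$.
\end{lemma}

\begin{proof}
Let $u_t=[D\sigma:D\phi]_t\in M$ and $u'_t=[D\sigma':D\phi']_t\in M'$ be the Connes cocycles. Then $D^{it}\psi=u_tu'_{-t}\psi$, and $u_t\psi=e^{itA}\psi$ with $A=\ln(d\sigma/d\phi')$. In the vector $\psi$ the mean of $A$ is $-S$ and the mean of $e^A$ is $1$. So the mean of $|A|$ is at most $S+2$. The same holds for $u'_t$, and (1) follows from $|e^{i\lambda}-1|^2\le2|\lambda|$.

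Since the first moment is finite, $\langle\psi,u_t\psi\rangle=1-itS+o(t)$. Hence $\|(u_t^*-1)\psi\|^2=o(t)$, and likewise for $u'_{-t}$. Therefore
$$
\langle\psi,D^{it}\psi\rangle=\langle u_t^*\psi,u'_{-t}\psi\rangle=1-it(S-S')+o(t)\ ,
$$
which gives (2).
\end{proof}

Now let $\omega$ be the state of the given cyclic and separating vector $\Omega$. Let $P\ge0$ be self-adjoint with $P\Omega=0$. Let $V(a)$ be one of the two groups $e^{\pm iaP}$, and assume that
\begin{equation}\label{hsm}
V(a)MV(a)^*\subset M\ ,\qquad a\ge0\ .
\end{equation}
For a state $\phi$ on $M$ we write
$$
\phi_a=\phi\circ\Ad V(a)\ ,\qquad e_P(\phi)=\|P^{1/2}\xi_\phi\|^2\in[0,\infty]\ .
$$
The function $e_P$ is lower semicontinuous for the norm topology.

\begin{theorem}[Ceyhan--Faulkner]\label{CFth}
Suppose that $S(\phi,\omega)<\infty$ and that $\phi$ is induced by a vector in the domain of $P^{1/2}$. Then, for almost every $a>0$,
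$$
\pi\,e_P(\phi_a)\le-\frac d{da}S(\phi_a,\omega)\ .
$$
\end{theorem}

We indicate how to read this off from \cite[\S2]{CF}. By Borchers' theorem \cite{Bor}, \eqref{hsm} defines a half-sided modular inclusion; the two signs are exchanged by an antiunitary. By Lemma 3 of \cite{CF}, $\xi_\phi$ has finite energy and finite relative entropy on both $M$ and $M'$. By Lemma 1 there, this persists for all the translated algebras. At a point of differentiability, the Corollary to Lemma 2 identifies the constant called $R$ in \cite{CF} with $-\frac1{2\pi}\frac d{da}S(\phi_a,\omega)$. Finally, Lemma 3 bounds the energy of the vector in the natural cone by twice this constant. See \cite{HL} for another approach to these results.

\subsection{Complete conformal nets}\label{nets}

Let $S^1=\mathbb R/2\pi\mathbb Z$, and write $\oint f=\frac1{2\pi}\int_0^{2\pi}f\,d\theta$. We denote by $\PI$ the set of finite unions of open intervals with disjoint closures, and by $E'$ the interior of the complement of $E\in\PI$.

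Let $\A$ be a local conformal net on the cylinder $\mathbb R\times S^1$ \cite{KL}, acting on $\H$, with vacuum vector $\Omega$ and vacuum state $\omega$. For an interval $I$ at time zero, $\A(I)$ is the algebra of the double cone with base $I$. For $E\in\PI$, $\A(E)$ is generated by the algebras of the components, and $\omega_E$ is the restriction of $\omega$ to it. We use the following standard facts \cite{BGL,KL,FH,CW}.

(a) The $\A(I)$ are factors with $\Omega$ cyclic and separating. They commute for disjoint intervals, and $\A(I)$ is generated by the $\A(J)$ with $\bar J\subset I$.

(b) There are two commuting stress-energy tensors $T_L,T_R$, with central charges $c_L,c_R$. We put
$$c=(c_L+c_R)/2>0\ .$$
For smooth real $f$ on $S^1$, the self-adjoint operators $T_L(f)$ and $T_R(f)$ have zero vacuum expectation. They are affiliated with $\A(I)$ if $f$ is supported in $I$. Each generates the flow of $f$ in one of the null coordinates, and acts covariantly on the algebras of double cones. If $f$ is in the span of $1,\cos\theta,\sin\theta$, they annihilate $\Omega$, and they are positive when $f\ge0$.

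(c) Put $T=T_L+T_R$. The Hamiltonian $H=T(1)=L_0+\bar L_0$ generates the time translations. The operators $T_L(f)-T_R(f)$ generate unitaries $U(\gamma)$, $\gamma\in{\rm Diff}^+(S^1)$, with $U(\gamma)\A(I)U(\gamma)^*=\A(\gamma I)$. These preserve the domain of $H$, and
\begin{equation}\label{anomaly}
U(\gamma)^*T(\gamma_*f)U(\gamma)=T(f)+\frac c6\oint f\,\Sch\gamma\ ,
\end{equation}
where $(\gamma_*f)\circ\gamma=\gamma'f$ and
$$
\Sch\gamma=\frac{\gamma'''}{\gamma'}-\frac32\Big(\frac{\gamma''}{\gamma'}\Big)^2+\frac{\gamma'^2-1}2\ .
$$

(d) If $I$ has midpoint $\theta_0$ and length $2\alpha$, its vacuum modular operator is
$$
\Delta_I=e^{-2\pi T(f_I)}\ ,\qquad f_I(\theta)=\frac{\cos(\theta-\theta_0)-\cos\alpha}{\sin\alpha}\ .
$$

(e) $T_L(f)$ and $T_R(f)$ are also defined for real $f$ with $\|f\|_{3/2}=\sum_k(1+|k|^{3/2})|\hat f_k|<\infty$. They are essentially self-adjoint on the domain of $H$, and on each vector of this domain they depend continuously on $f$ in this norm \cite[\S4]{CW}. This covers all piecewise smooth $C^1$ functions, for which $\hat f_k=O(|k|^{-3})$.

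Chiral nets are included as the case $T_R=0$.

\begin{definition}
We call $\A$ \emph{complete} if:

(i) $H$ has compact resolvent, and its kernel is $\mathbb C\Omega$;

(ii) for $E\in\PI$, $\A(E)$ is naturally the tensor product of the algebras of its components;

(iii) $\A(E)'=\A(E')$ for $E\in\PI$.

We let $N(\Delta)$ be the rank of $1_{[0,\Delta]}(H)$, and $g$ the minimum of $1$ and the lowest nonzero eigenvalue of $H$.
\end{definition}

Conditions (i) and (ii) are the usual consequences of a finite partition function (cf. \cite{BDL}). Condition (iii) says that the global index is one. It is the operator algebraic counterpart of modular invariance \cite{KL,BCKLM}. From now on all nets are complete.

\section{Mutual information in the case of complete nets}\label{complete}

\subsection{Inequality from the spectral gap}

For $E\in\PI$ and small $\e>0$, let $E_\e$ be obtained by shortening each component by $\e$ at both ends. The next lemma converts a nonzero overlap with the vacuum into a bound on relative entropy. It is an analogue for nets of the use of approximate ground state projections in \cite{Has,AKLV}.

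\begin{lemma}\label{gap}
Divide the components of $E\in\PI$ into groups $B_1,\dots,B_k$, and let $\sigma=\omega_{B_1}\otimes\dots\otimes\omega_{B_k}$. Suppose that $\eta\in\H$ satisfies
$$
\|\eta\|\le1\ ,\qquad|\langle\Omega,\eta\rangle|\ge\delta>0\ ,\qquad\|x\eta\|^2\le\Lambda\,\sigma(x^*x)\quad(x\in\A(E))\ .
$$
If $0<\e\le1$ and each component is longer than $2\e$, then on $\A(E_\e)$
$$
S(\omega,\sigma)\le\ln\Lambda+\frac{24}{\delta^2\e g}\ .
$$
\end{lemma}

\begin{proof}
For $m>0$ and real $p$ we have
$$
\cos\big(\e\sqrt{p^2-m^2}\big)=\frac12\Tr\exp\e\begin{pmatrix}ip&m\\m&-ip\end{pmatrix}\ .
$$
The Dyson expansion in powers of $m$ shows that this is the Fourier transform, in $p$, of a positive measure on $[-\e,\e]$. Its mass is $\cosh\e m$, as we see by taking $p=0$. For $m\ge g$ put
$$
\chi_m(u)=\frac{\cos\big(\e\sqrt{(u+m-g)^2-m^2}\big)}{\cosh\big(\e\sqrt{g(2m-g)}\big)}\ .
$$
Then $\chi_m(0)=1$, and $|\chi_m(u)|\le2e^{-\e\sqrt{gm}}$ for $u\ge g$. Also $\chi_m(u)=\int e^{isu}d\mu(s)$ for a complex measure $\mu$ on $[-\e,\e]$ of total variation at most $e^{\e m}$.

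Let $\eta_m=\chi_m(H)\eta/\langle\Omega,\eta\rangle$. Then
\begin{equation}\label{etam}
\langle\eta_m,\Omega\rangle=1\ ,\qquad0\le\|\eta_m\|^2-1\le4\delta^{-2}e^{-2\e\sqrt{gm}}\ .
\end{equation}
For $|s|\le\e$, $\Ad e^{-isH}$ maps the algebra of each component of $E_\e$ into that of the corresponding component of $E$. It preserves $\omega$, so $\sigma\circ\Ad e^{-isH}=\sigma$ on $\A(E_\e)$. Thus $\|xe^{isH}\eta\|^2\le\Lambda\sigma(x^*x)$ for $x\in\A(E_\e)$, and integrating against $\mu$ gives
$$
\|x\eta_m\|^2\le\Lambda_m\sigma(x^*x)\ ,\qquad\Lambda_m=\Lambda\delta^{-2}e^{2\e m}\ .
$$

Let $x+y=1$ in $\A(E_\e)$. Then
$$
1=\langle\eta_m,x\Omega\rangle+\langle y^*\eta_m,\Omega\rangle\le\|\eta_m\|\,\omega(x^*x)^{1/2}+\Lambda_m^{1/2}\sigma(yy^*)^{1/2}\ .
$$
By the Cauchy--Schwarz inequality, for every $t>0$,
\begin{equation}\label{cs}
\omega(x^*x)+t^{-1}\sigma(yy^*)\ge\frac1{\|\eta_m\|^2+t\Lambda_m}\ge1-\big(\|\eta_m\|^2-1\big)-t\Lambda_m\ .
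\end{equation}

Put $t_0=\delta^2/\Lambda$. Taking $x=1$ in the hypothesis shows that $t_0\le1$. For $t=t_0e^{-r}$ with $r\ge0$, choose $m=g+r/4\e$. By \eqref{etam}, the right hand side of \eqref{cs} is then at least $1-4\delta^{-2}e^{-\sqrt{\e gr}}-e^{2-r/2}$. Insert this in Kosaki's formula, and discard the part $t>t_0$ of the integral. We get
$$
S(\omega,\sigma)\le-\ln t_0+\int_0^\infty\Big(4\delta^{-2}e^{-\sqrt{\e gr}}+e^{2-r/2}\Big)dr
=\ln\frac\Lambda{\delta^2}+\frac8{\delta^2\e g}+2e^2\ .
$$
The lemma follows, since $\ln\delta^{-2}\le\delta^{-2}$, $2e^2<15$ and $\delta^2\e g\le1$.
\end{proof}

\begin{corollary}\label{finite}
For $E$ and $\sigma$ as in Lemma \ref{gap}, $S(\omega_E,\sigma)<\infty$.
\end{corollary}

\begin{proof}
Apply the lemma to a slight enlargement of $E$, with $\Lambda=1$ and $\eta$ the canonical purification of the product state. We have $\langle\Omega,\eta\rangle>0$, because orthogonal vectors of the natural cone have orthogonal supports.
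\end{proof}

\subsection{Duality}

Let $d(x,y)=2|\sin\frac{x-y}2|$. For an interval $I$, let $d_I$ be the distance between its endpoints.

\begin{definition}\label{defG}
For $A,B\in\PI$ with disjoint closures, the mutual information is $F(A,B)=S(\omega_{A\cup B},\omega_A\otimes\omega_B)$. For $E\in\PI$ let $\sigma_E=\otimes_I\omega_I$, where $I$ runs over the components of $E$, and put
$$
\Sigma(E)=S(\omega_E,\sigma_E)\ ,\qquad G(E)=\frac c3\sum_I\ln d_I-\Sigma(E)\ .
$$
\end{definition}

This is the regularized entropy of \cite{LX,X18}. By Corollary \ref{finite} and Th. \ref{props}(2), all these quantities are finite and
\begin{equation}\label{FG}
F(A,B)=G(A)+G(B)-G(A\cup B)\ .
\end{equation}

A \emph{configuration} is a set $X=\{x_1,\dots,x_{2n}\}$ with $x_1<\dots<x_{2n}<x_1+2\pi$. Indices are taken cyclically. We write $I_j=(x_j,x_{j+1})$ and denote the length of $I_j$ by $2\alpha_j$, so that $d_{I_j}=2\sin\alpha_j$ and $\sum_j\alpha_j=\pi$. Each of the two complementary sets with boundary $X$ consists of the $I_j$ with $j$ of one parity.

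\begin{theorem}\label{duality}
$G(E)=G(E')$ for every $E\in\PI$.
\end{theorem}

\begin{proof}
The case of one interval is trivial. Let $n\ge2$, and let $E$ be the union of the $I_j$ with $j$ even.

\emph{Step 1: the spatial derivative.} Define $f_X=(-1)^jf_{I_j}$ on $\bar I_j$. This function is $C^1$ and piecewise smooth. It satisfies $f_X'''+f_X'=0$ away from $X$, and $f_X''$ jumps at $x_j$ by $-(-1)^j(\cot\alpha_{j-1}+\cot\alpha_j)$.

The function $k=f_X-(-1)^jf_{I_j}$ vanishes on $I_j$, and its mollifications converge to it in $\|\cdot\|_{3/2}$. By (a), (b) and (e), $e^{itT_L(k)}$ commutes with $\A(I_j)$. Since $e^{itT_L(f_{I_j})}$ normalizes $\A(I_j)$, the Trotter formula shows that $T_L(f_X)$ and $(-1)^jT_L(f_{I_j})$ generate the same automorphisms of $\A(I_j)$. The same is true for $T_R$.

By (d), $e^{-2\pi itT(f_X)}$ therefore implements the modular group of $\sigma_E$ on $\A(E)$, and the reversed modular group of $\sigma_{E'}$ on $\A(E')=\A(E)'$. So does $(d\sigma_E/d\sigma_{E'})^{it}$. As $\A(E)$ is a factor,
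\begin{equation}\label{spatial}
-\ln\frac{d\sigma_E}{d\sigma_{E'}}=2\pi T(f_X)+\lambda
\end{equation}
for some real $\lambda$. Lemma \ref{balance}(2), applied to $\Omega$, gives $\lambda=\Sigma(E)-\Sigma(E')$.

\emph{Step 2: moving one endpoint.} Let $w$ be smooth, supported in a small interval around $x_j$, and equal to $1$ near $x_j$. Let $\gamma_s$ be its flow, and let $\phi_s$ be the state of $\psi_s=U(\gamma_s)^*\Omega$. By \eqref{anomaly} and (e), if $\|f\|_{3/2}<\infty$ then
\begin{equation}\label{first}
\phi_s\big(2\pi T(f)\big)=-\frac c6\int_0^{2\pi}f\,\Sch\gamma_s\,d\theta=-\frac{cs}6\int_0^{2\pi}f\,(w'''+w')\,d\theta+O(s^2)\ .
\end{equation}

Any $I_l$ is contained, together with the support of $w$, in an interval $J$. Since $U(\gamma_s)\in\A(J)$, we have $\phi_s=\omega$ on $\A(J)'$. Hence the relative entropy of $\phi_s$ and $\omega$ on $\A(J)$ is $\phi_s(2\pi T(f_J))$. This is $O(s^2)$ by \eqref{first}, because $f_J'''+f_J'=0$. By monotonicity the relative entropy on $\A(I_l)$ is $O(s^2)$ as well.

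The state $\phi_s$ on $\A(E)$ is the vacuum state on $\A(\gamma_sE)$, transported by $U(\gamma_s)$. So Th. \ref{props}(2) gives
$$
S(\phi_s,\sigma_E)=\Sigma(\gamma_sE)+O(s^2)\ ,\qquad S(\phi_s,\sigma_{E'})=\Sigma(\gamma_sE')+O(s^2)\ .
$$
Apply Lemma \ref{balance}(2) to $\psi_s$, use \eqref{spatial} and \eqref{first}, and integrate by parts. The result is
$$
\Sigma(\gamma_sE)-\Sigma(\gamma_sE')=\lambda-\frac{cs}6(-1)^j(\cot\alpha_{j-1}+\cot\alpha_j)+O(s^2)\ .
$$
Thus $\Sigma(E)-\Sigma(E')$ and $\frac c3\sum_l(-1)^l\ln(2\sin\alpha_l)$ have the same partial derivatives with respect to all the $x_j$. So $G(E)-G(E')$ is constant on the convex set of configurations. For equally spaced points it vanishes, by rotation invariance.
\end{proof}

We may therefore write $G(X)$ for the common value of $G$ on the two sets with boundary $X$.

\subsection{Formal properties of the regularized entropy}

Let $n\ge2$. Let $B_j$ be the union of the $I_l$ with $l\ne j$ and $l\equiv j$ mod $2$, and put
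$$
F_j(X)=F(I_j,B_j)\ ,\qquad X_j=X\setminus\{x_j,x_{j+1}\}\ .
$$

\begin{proposition}\label{formal}
(1) $F_j(X)=\frac c3\ln d_{I_j}+G(X_j)-G(X)$.

(2) As functions of $x_j$, $F_{j-1}$ is non-decreasing and $F_j$ is non-increasing, and
$$
\frac\partial{\partial x_j}(F_{j-1}-F_j)=\frac c6(\cot\alpha_{j-1}+\cot\alpha_j)\ .
$$

(3) The functions $G/c$ and $F_j/c$ are locally Lipschitz, with constants independent of the net.
\end{proposition}

\begin{proof}
(1) is \eqref{FG} together with Th. \ref{duality}. In (2), monotonicity follows from Th. \ref{props}(1). The formula follows from (1), since neither $X_{j-1}$ nor $X_j$ contains $x_j$.

By (2), the increments of $F_j$ in $x_j$ are dominated by those of $F_{j-1}-F_j$. By (1), $G/c$ is then locally Lipschitz in each $x_j$, with constants independent of the net. This holds for configurations of any size, so (1) gives the claim for $F_j/c$.
\end{proof}

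\section{Mutual information and the light spectrum}\label{light}

For a configuration with $n\ge2$ we have $\alpha_{j-1}+\alpha_j<\pi$, so $\cot\alpha_{j-1}+\cot\alpha_j>0$. We can therefore define $\vartheta(X)\in(0,\pi/2)$ and $\kappa(X)<1/12$ by
\begin{equation}\label{theta}
\cos\vartheta(X)=\frac{\sum_j\cos\alpha_j/\sin\alpha_j}{\sum_j1/\sin\alpha_j}\ ,\qquad\kappa(X)=\frac1{12}\Big(1-\frac{4\vartheta(X)^2}{\pi^2}\Big)\ .
\end{equation}
For $2n$ equally spaced points, $\kappa(X)=(1-n^{-2})/12$. Let $\kappa_*(X)<1/12$ be the maximum of $\kappa(Y)$ over the configurations $Y\subset X$ with at least four points.

\begin{theorem}\label{main}
Let $X$ be a configuration of $2n\ge4$ points, and let $\kappa>\kappa_*(X)$. There is a constant $C$, depending only on $X$ and $\kappa$, such that for every complete conformal net
$$
0\le R(X)-G(X)\le2(n-1)\ln N(\kappa c)+C\Big(\sqrt{c/g}+1/g\Big)\ .
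$$
\end{theorem}

\subsection{Basic idea}

Every non-crossing pairing joins two neighbouring points. So the formula $G=R$ amounts, by induction, to the vanishing of at least one of the $F_j$. We do not need to know which one.

The canonical purification $\xi_j$ of the vacuum on $\A(I_j)\otimes\A(B_j)$ is a vector in $\H\otimes\H$. Its energy in the first factor is bounded by the rate at which $F_j$ changes when the endpoints of $I_j$ move. Duality fixes a weighted sum of these rates, so some $\xi_j$ has low energy. If there are few states of low energy, a fixed fraction of $\xi_j$ has small Schmidt rank. Lemma \ref{gap} then bounds $F_j$.

\subsection{Inequality from half-sided modular inclusions}

We first remove the assumption of finite energy from Th. \ref{CFth}.

\begin{proposition}\label{production}
In the setting of \eqref{hsm}, let $\phi$ be a state with $S(\phi,\omega)<\infty$. Then, for $a\ge0$,
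$$
S(\phi,\omega)-S(\phi_a,\omega)\ge\pi\int_0^ae_P(\phi_b)\,db\ .
$$
\end{proposition}

\begin{proof}
For $r>0$ the vector $\psi_r=r^{-1}\int_0^rV(b)^*\xi_\phi\,db$ lies in the domain of $P$, and $\psi_r\to\xi_\phi$ as $r\to0$. Let $\lambda_r=\|\psi_r\|^2$, and let $\phi^r$ be the state of $\psi_r/\|\psi_r\|$. By the Cauchy--Schwarz inequality,
$$
\lambda_r\phi^r\le\bar\phi^r:=r^{-1}\int_0^r\phi_b\,db\ .
$$
Th. \ref{props}(1) gives $S(\bar\phi^r,\omega)\le S(\phi,\omega)$. As $\lambda_r\to1$, Th. \ref{props}(3) gives
$$
\limsup_{r\to0}S(\phi^r,\omega)\le S(\phi,\omega)\ .
$$
The function $b\mapsto S(\phi^r_b,\omega)$ is non-increasing, so by Th. \ref{CFth}
$$
S(\phi^r,\omega)\ge S(\phi^r_a,\omega)+\pi\int_0^ae_P(\phi^r_b)\,db\ .
$$
Now let $r\to0$. Since $\phi^r_b\to\phi_b$ in norm, the claim follows from Fatou's lemma and the lower semicontinuity of $S$ and $e_P$.
\end{proof}

\subsection{The energy of the canonical purifications}

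Let $I_+=(0,\pi)$. A M\"obius map $h$ of $I_+$ onto $I_j$ satisfies $h'(0)h'(\pi)=\sin^2\alpha_j$. Let $h_j$ be the one with $h_j'(0)=h_j'(\pi)=\sin\alpha_j$. Consider
$$
M_j=\A(I_+)\,\bar\otimes\,\A(B_j)
$$
on $\H\otimes\H$, with the cyclic and separating vector $\Omega\otimes\Omega$. By the split property there is an isomorphism
$$
\iota_j:M_j\to\A(I_j\cup B_j)\ ,\qquad\iota_j(x\otimes y)=U(h_j)xU(h_j)^*\,y\ .
$$
It carries $\omega\otimes\omega$ to $\omega_{I_j}\otimes\omega_{B_j}$. Let $\xi_j\in\H\otimes\H$ be the canonical purification of $\omega\circ\iota_j$.

\begin{lemma}\label{marginal}
The state of $\xi_j$ agrees with $\omega$ on each of $\A(I_+)\otimes1$, $1\otimes\A(B_j)$ and $\A(I_+')\otimes1$.
\end{lemma}

\begin{proof}
The first two cases hold by definition. The modular conjugation of $M_j$ fixes both $\xi_j$ and $\Omega\otimes\Omega$, and maps $\A(I_+)\otimes1$ onto $\A(I_+)'\otimes1$. This gives the third.
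\end{proof}

For a semibounded operator $A$ on $\H$, we write $\langle A\rangle_j$ for the value at $\xi_j$ of the quadratic form of $A\otimes1$.

\begin{proposition}\label{energy}
We have
$$
\sum_{j=1}^{2n}\frac{\langle H\rangle_j}{\sin\alpha_j}\le\frac c{3\pi}\sum_{j=1}^{2n}\cot\alpha_j\ .
$$
In particular $\langle H\rangle_j\le\frac c{3\pi}\cos\vartheta(X)$ for some $j$.
\end{proposition}

\begin{proof}
Let $p_\pm=(1\pm\cos\theta)/2$. The flow of $p_+$ fixes $\pi$ and moves $0$ with unit speed. The flow of $p_-$ fixes $0$ and moves $\pi$ with unit speed. Put
$$
e_j^\pm=\langle T_L(p_\pm)\rangle_j+\langle T_R(p_\pm)\rangle_j\in[0,\infty]\ .
$$
The sum of the four positive operators $T_L(p_\pm)$, $T_R(p_\pm)$ equals $H$ on a core for $H$. So $H$ is their form sum, and $\langle H\rangle_j=e_j^++e_j^-$.

Fix $j$ and $p=p_\pm$. Let $V_L(s)$ and $V_R(s)$ be the unitary groups generated by $P_L=T_L(p)\otimes1$ and $P_R=T_R(p)\otimes1$, with the signs chosen so that they shrink the double cone over $I_+$ for $s\ge0$. They commute, and each satisfies \eqref{hsm} for $M_j$. The product $V_L(s)V_R(s)$ moves one endpoint of $I_+$ inwards along the time zero circle.

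For small $a_0>0$ and $|s|,|t|\le a_0$, the translated double cone lies in the double cone over a slightly larger interval. Using $\iota_j$ for this larger interval, we define states on $M_j$ by
$$
\phi_{s,t}=\omega\circ\iota_j\circ\Ad\big(V_L(s)V_R(t)\big)\ .
$$
They are norm continuous in $(s,t)$, and $S_{s,t}=S(\phi_{s,t},\omega\otimes\omega)$ is finite by Corollary \ref{finite}. Moreover $S_{s,s}$ is the value of $F_j$ when the relevant endpoint of $I_j$ has moved inwards by $s\sin\alpha_j+O(s^2)$.

For $s<t$, two applications of Prop. \ref{production} give
$$
S_{s,s}-S_{t,t}\ge\pi\int_s^t\big(e_{P_L}(\phi_{b,s})+e_{P_R}(\phi_{t,b})\big)\,db\ .
$$
Take $(s,t)=(0,a)$ or $(s,t)=(-a,0)$. By lower semicontinuity,
$$
\liminf_{a\downarrow0}\frac{S_{0,0}-S_{a,a}}a\ge\pi e_j^\pm\ ,\qquad\liminf_{a\downarrow0}\frac{S_{-a,-a}-S_{0,0}}a\ge\pi e_j^\pm\ .
$$

Now increase $x_j$. This moves the left endpoint of $I_j$ inwards and the right endpoint of $I_{j-1}$ outwards. Comparing the last two inequalities with Prop. \ref{formal}(2), we find
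$$
\frac{\pi e_{j-1}^-}{\sin\alpha_{j-1}}+\frac{\pi e_j^+}{\sin\alpha_j}\le\frac c6(\cot\alpha_{j-1}+\cot\alpha_j)\ .
$$
Summing over $j$ gives the first statement. The second follows from \eqref{theta}.
\end{proof}

\subsection{Lowering the energy by a diffeomorphism}

The bound of Prop. \ref{energy} is not yet below $c/12$, since $1/3\pi>1/12$. But by Lemma \ref{marginal} the energy of $\xi_j$ is concentrated at the two endpoints of $I_+$, and a diffeomorphism can lower it. We follow the method of \cite{FH}.

\begin{proposition}\label{diffeo}
Let $\kappa'>\kappa(X)$. There is $\gamma\in{\rm Diff}^+(S^1)$ such that, for every complete net and for $j$ as in Prop. \ref{energy},
$$
\langle U(\gamma)^*HU(\gamma)\rangle_j\le\kappa'c\ .
$$
\end{proposition}

\begin{proof}
Let $v>0$ be smooth and equal to $1$ near $0$ and $\pi$. Put
$$
m(v)=\oint\frac1v\ ,\qquad q(v)=\oint\Big(v-\frac{v'^2}v\Big)\ ,
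$$
and choose $\gamma$ with $\gamma'=1/(m(v)v)$. Then $\gamma_*v=1/m(v)$, and \eqref{anomaly} becomes
\begin{equation}\label{conj}
U(\gamma)^*HU(\gamma)=\frac c{12}+m(v)\Big(T(v)-\frac c{12}q(v)\Big)\ .
\end{equation}
In particular $T(v)$ is semibounded, and has the same domain and form domain as $H$.

We claim that $\langle T(v)\rangle_j=\langle H\rangle_j$. Write $v=1+w_1+w_2$, with $w_1$ supported in $I_+$ and $w_2$ in $I_+'$. By Lemma \ref{marginal}, $T(w_i)\otimes1$ has the same spectral distribution in $\xi_j$ as $T(w_i)$ has in $\Omega$. So $\xi_j$ is in its domain, and the expectation is zero. For $\zeta$ in the domain of $H\otimes1$ we have, omitting the factors $\otimes1$,
$$
\langle T(v)\zeta,\xi_j\rangle=\langle H\zeta,\xi_j\rangle+\sum_i\langle\zeta,T(w_i)\xi_j\rangle\ .
$$
Letting $\zeta\to\xi_j$ in the form norm of $H\otimes1$ proves the claim.

Write $\vartheta=\vartheta(X)$. By \eqref{conj} and Prop. \ref{energy},
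\begin{equation}\label{opt}
\langle U(\gamma)^*HU(\gamma)\rangle_j\le\frac c{12}\Big(1+m(v)\Big(\frac4\pi\cos\vartheta-q(v)\Big)\Big)\ .
\end{equation}
Consider $v_0=1+\cos\vartheta\,|\sin\theta|$. Since $v_0'^2=\cos^2\vartheta-(v_0-1)^2$, we have
$$
v_0-\frac{v_0'^2}{v_0}=2(v_0-1)+\frac{\sin^2\vartheta}{v_0}\ .
$$
Therefore
$$
m(v_0)=\frac{2\vartheta}{\pi\sin\vartheta}\ ,\qquad q(v_0)=\frac4\pi\cos\vartheta+m(v_0)\sin^2\vartheta\ .
$$
So for $v=v_0$ the right hand side of \eqref{opt} equals $\kappa(X)c$. As $v_0(0)=v_0(\pi)=1$, the function $v_0$ is a limit of admissible functions $v$ in the Sobolev space $H^1$, where $m$ and $q$ are continuous on positive functions. A sufficiently close approximation gives $\gamma$.
\end{proof}

\subsection{The proof of Theorem \ref{main}}

\begin{proposition}\label{key}
Let $\kappa>\kappa(X)$. There is $C=C(X,\kappa)$ such that for every complete net
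$$
\min_jF_j(X)\le2\ln N(\kappa c)+C\Big(\sqrt{c/g}+1/g\Big)\ .
$$
\end{proposition}

\begin{proof}
Choose $\kappa(X)<\kappa'<\kappa$, and put $2\delta=1-\kappa'/\kappa$ and $N=N(\kappa c)$. Take $j$ and $\gamma$ as in Prop. \ref{diffeo}. Let $\tau_1,\tau_2$ be the reduced density matrices of $\xi_j$ on the two copies of $\H$. The projection
$$
Q=U(\gamma)^*1_{[0,\kappa c]}(H)U(\gamma)
$$
has rank $N$, and $\Tr(\tau_1Q)\ge2\delta$ by Markov's inequality.

Let $Q_0$ be the spectral projection of $\tau_1$ for $[\delta/N,1]$. Its rank is at most $N/\delta$. Since $\Tr(\tau_1(1-Q_0)Q)\le\delta$, we have $\Tr(\tau_1Q_0)\ge\delta$. Consider the vector
$$
\zeta=(Q_0\otimes1)\xi_j=\sum_is_i\,a_i\otimes b_i\ ,
$$
written in its Schmidt decomposition. The sum has at most $N/\delta$ terms, with $s_i^2\ge\delta/N$, and $\langle\xi_j,\zeta\rangle\ge\delta$. The $a_i\otimes b_i$ are eigenvectors of $\tau_1\otimes\tau_2$ with eigenvalues $s_i^4$. Hence, for $x\in M_j$,
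$$
\|x\zeta\|^2\le\Big(\sum_is_i^{-2}\Big)\sum_is_i^4\,\|x(a_i\otimes b_i)\|^2\le\frac{N^2}{\delta^2}\,\Tr\big((\tau_1\otimes\tau_2)x^*x\big)\ .
$$
By Lemma \ref{marginal}, the last trace is $(\omega\otimes\omega)(x^*x)$.

The map $x\xi_j\mapsto\iota_j(x)\Omega$ extends to a unitary $W:\H\otimes\H\to\H$ with $Wx=\iota_j(x)W$ for $x\in M_j$. So $\eta=W\zeta$ satisfies the hypotheses of Lemma \ref{gap}, with $E=I_j\cup B_j$, $\sigma=\omega_{I_j}\otimes\omega_{B_j}$ and $\Lambda=N^2/\delta^2$. This bounds $F((I_j)_\e,(B_j)_\e)$.

By Prop. \ref{formal}(3) there are $\e_0\in(0,1]$ and $C_0$, depending only on $X$, such that shortening the intervals by $\e\le\e_0$ changes $F_j$ by at most $C_0c\e$. Thus
$$
F_j(X)\le2\ln\frac N\delta+\frac{24}{\delta^2\e g}+C_0c\e\ ,\qquad0<\e\le\e_0\ .
$$
Take $\e=\min(\e_0,(cg)^{-1/2})$.
\end{proof}

We now prove Theorem \ref{main}. Put ${\cal D}(X)=R(X)-G(X)$. For two points ${\cal D}=0$ by definition. Let $n\ge2$. A non-crossing pairing of $X$ contains a pair $\{x_j,x_{j+1}\}$, and removing this pair leaves an arbitrary non-crossing pairing of $X_j$. Hence
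$$
R(X)=\min_j\Big(\frac c3\ln d_{I_j}+R(X_j)\Big)\ .
$$
Subtracting $G(X)$ and using Prop. \ref{formal}(1), we obtain
$$
{\cal D}(X)=\min_j\big(F_j(X)+{\cal D}(X_j)\big)\ .
$$
Since $F_j\ge0$, induction on $n$ gives ${\cal D}\ge0$. Also
$$
{\cal D}(X)\le\min_jF_j(X)+\max_j{\cal D}(X_j)\ .
$$
The upper bound follows by induction from Prop. \ref{key}, which applies to each of the finitely many configurations $Y\subset X$ with at least four points. \hfill$\blacksquare$

\section{Large central charge}\label{cons}

\subsection{The Ryu--Takayanagi formula}

\begin{corollary}\label{largec}
Consider a sequence of complete conformal nets such that $cg\to\infty$ and $\ln N(\kappa c)=o(c)$ for every $\kappa<1/12$. Then, for every $E\in\PI$ with set of endpoints $X$,
$$
G(E)=R(X)+o(c)\ .
$$
\end{corollary}

\begin{proof}
Apply Theorem \ref{main} with $\kappa_*(X)<\kappa<1/12$.
\end{proof}

By \eqref{FG}, this determines to leading order the mutual information of any two separated unions of intervals. Inequalities proved for minimal surfaces carry over. For instance, the monogamy inequality of \cite{HHM} gives, for separated $A_1,A_2,A_3\in\PI$,
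$$
F(A_1,A_2\cup A_3)\ge F(A_1,A_2)+F(A_1,A_3)-o(c)\ .
$$

\begin{remark}\label{primary}
{\rm One may count only Virasoro primaries in $N$. Indeed, for any $\beta>0$ a primary has at most
$$
e^{\beta\Delta}\prod_{k\ge1}(1-e^{-\beta k})^{-2}\le e^{\beta\Delta+\pi^2/3\beta}
$$
descendants of total level at most $\Delta$. So $\ln N(\kappa c)$ changes by $O(\sqrt c)$, which is absorbed in the error term of Theorem \ref{main}.}
\end{remark}

\subsection{Two intervals and the size of the error}

For four points, $F(I_1,I_3)$ is a non-decreasing function $F(z)$ of the cross ratio
$$
z=\frac{d(x_1,x_2)\,d(x_3,x_4)}{d(x_1,x_3)\,d(x_2,x_4)}\in(0,1)\ .
$$
The complementary pair of intervals has cross ratio $1-z$. Theorem \ref{duality} becomes
\begin{equation}\label{cross}
F(z)-F(1-z)=\frac c3\ln\frac z{1-z}\ .
\end{equation}

\begin{corollary}\label{two}
For each $\kappa>1/16$ there is a constant $C$ such that, for every complete net and all $0<z<1$,
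$$
0\le F(z)-\frac c3\max\Big(0,\ln\frac z{1-z}\Big)\le2\ln N(\kappa c)+C\Big(\sqrt{c/g}+1/g\Big)\ .
$$
\end{corollary}

\begin{proof}
By \eqref{cross}, the middle expression is $F(\min(z,1-z))$, which lies between $0$ and $F(1/2)$. For four equally spaced points, all the $F_j$ equal $F(1/2)$ and $\kappa(X)=1/16$. Apply Prop. \ref{key}.
\end{proof}

\begin{proposition}\label{lower}
There is an absolute constant $a_0>0$ such that $F(1/2)\ge a_0\sqrt c-2$ for every complete net with $c\ge1$.
\end{proposition}

\begin{proof}
Let $X=\{0,\pi/2,\pi,3\pi/2\}$ and $K=2\pi T(f_X)$. In \eqref{spatial} we have $\lambda=0$, and $\Sigma(E)=\Sigma(E')=F(1/2)$. So Lemma \ref{balance}(1) gives, for $s>0$,
\begin{equation}\label{small}
\|(e^{-isK}-1)\Omega\|^2\le8s\,\big(F(1/2)+2\big)\ .
\end{equation}

The function $f_X$ has the sign of $-\sin2\theta$, so its second Fourier coefficient is nonzero. Hence the component of $K\Omega$ with energy $2$ is $a\sqrt c\,\zeta$, where $a>0$ is an absolute constant and $\zeta$ is a unit vector in the span of $L_{-2}\Omega$ and $\bar L_{-2}\Omega$. By the Virasoro relations, $L_k$ and $\bar L_k$ map $\Omega$ and $\zeta$ to vectors of norm at most an absolute constant times $\sqrt c\,(1+|k|^{3/2})$. Since $\|f_X\|_{3/2}<\infty$, both $\|K\Omega\|$ and $\|K\zeta\|$ are at most $b\sqrt c$, with $b$ absolute.

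The function $\varphi(s)=\langle\zeta,(e^{-isK}-1)\Omega\rangle$ therefore satisfies
$$
\varphi(0)=0\ ,\qquad|\varphi'(0)|=a\sqrt c\ ,\qquad|\varphi''|\le b^2c\ .
$$
At $s=a/(b^2\sqrt c)$ we get $|\varphi(s)|\ge a^2/2b^2$. By \eqref{small}, $F(1/2)+2\ge a^3\sqrt c/32b^2$.
\end{proof}

So if $g$ is bounded below and $\ln N(\kappa c)=O(\sqrt c)$ for some $\kappa>1/16$, the mutual information at the transition point is exactly of order $\sqrt c$.

\subsection{Examples and limitations}\label{examples}

Holomorphic chiral nets are complete, and so are rational full CFTs of global index one, such as the Longo--Rehren nets \cite{KLM,KL}. Theorem \ref{main} applies to all of them. When it is read backwards, it says that a violation of the Ryu--Takayanagi formula of order $c$ forces exponentially many states below $c/12$, as long as $cg\to\infty$.

The hypothesis of Corollary \ref{largec} describes pure three-dimensional gravity, or gravity coupled to matter with $e^{o(c)}$ states below the black hole threshold. It is compatible with modular invariance of the partition function \cite{DP}; see also \cite{CLM}. Extremal holomorphic theories in the sense of \cite{Wit} would satisfy it. For them, Remark \ref{primary} and Theorem \ref{main} give $R(X)-G(X)=O(\sqrt c)$ for every $X$. We do not prove that such theories exist at large $c$.

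Theories with Hagedorn growth of the light spectrum, such as symmetric orbifolds, are sparse in the sense of \cite{HKS} but not in ours. For them our bound is of order $c$. It would be interesting to know which exponential growth rates below $c/12$ still imply the Ryu--Takayanagi formula.

\end{document}
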